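# The fourth moment of the Riemann zeta-function in almost all short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E_2(T)$ be the error term in the asymptotic formula for the fourth moment of $|\zeta(\frac12+it)|$. We prove that, for an absolute constant $\delta>0$,
$$\int_T^{2T}\big(E_2(t+H)-E_2(t)\big)^2dt\ll T^{1-\delta}(H^2+T)\qquad(0<H\le T).$$
Hence the asymptotic formula holds, with a power saving, in almost all intervals of length $T^{1/2-\delta/4}$. The earlier threshold $T^{1/2}$ goes back to Iwaniec and to Ivić and Motohashi.

## 1. Introduction

The fourth moment is the highest moment of $|\zeta(\frac12+it)|$ whose asymptotic behaviour is known. One writes
$$\int_0^T|\zeta(\tfrac12+it)|^4dt=T\mathcal P(\log T)+E_2(T),\tag{1.1}$$
with $\mathcal P$ a polynomial of degree four. From Motohashi's spectral decomposition [Mo], Ivić and Motohashi [IM1], [IM2] obtained
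$$E_2(T)\ll T^{2/3}\log^CT,\qquad \int_0^TE_2^2(t)\,dt\ll T^2\log^CT.\tag{1.2}$$
They extended the theory off the critical line in [IM3]; see [DPT] for recent work on (1.2). The exponents already occur in a theorem of Iwaniec [Iw]: if $T^{1/2}\le T_0\le T$, and $I_1,\dots,I_n$ are disjoint intervals of length $T_0$ in a range $t\asymp T$, then
$$\sum_{j\le n}\int_{I_j}|\zeta(\tfrac12+it)|^4dt\ll T^\varepsilon\big(nT_0+n^{1/2}TT_0^{-1/2}\big).\tag{1.3}$$

By (1.2), formula (1.1) can be localized to every interval of length $T^{2/3+\varepsilon}$, and to almost every interval of length $T^{1/2+\varepsilon}$. Our purpose is to pass the second threshold. The mean square bound in (1.2) is sharp up to logarithms [I], so the gain must come from the difference $E_2(t+H)-E_2(t)$ itself. We do not improve the pointwise exponent $2/3$, and we have not computed our saving, which is small.

The closest recent work is that of de Faveri and Pandey [FP], who improved the sixth and twelfth moment bounds. They exclude one way in which (1.3) could be sharp at $T_0=T^{1/2}$, namely a value of size $T^{1/8}$ in each interval. For an asymptotic formula one must also exclude deviations produced by moderate values.

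We regard a weighted fourth moment as a bilinear form in Farey fractions and average it over $SL_2(\mathbb Z)$. The use of Farey fractions follows Jutila's proof [J1] of (1.3) and his circle method [J2]. The Hilbert–Schmidt norm of the averaged operator just fails to give a saving, so we use the fourth Schatten norm; compare the use of higher traces by Guth and Maynard [GM].

This leads to quadrilinear integrals of the type studied by Christ [C2]. From him we take the reduction to trilinear smoothing, which originates in [B] and [C1], and to sublevel sets. His theorem does not apply here, since our four functions satisfy a linear relation and we need polynomial uniformity. We replace his sublevel set analysis by an argument with additive cubes.

Section 2 states the results. Section 3 contains an $L^4$ estimate, which is used in Section 4 to reduce the problem to traces. Sections 5 and 6 treat two complementary classes of weights, and Section 7 completes the proofs.

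## 2. The fourth moment in short intervals – notation and results

**THEOREM 1.** *There is an absolute constant $\delta>0$ such that, uniformly for $0<H\le T$,*
$$\int_T^{2T}\big(E_2(t+H)-E_2(t)\big)^2dt\ll T^{1-\delta}(H^2+T).\tag{2.1}$$

Chebyshev's inequality gives the following.

**COROLLARY.** *Let $T^{1/2-\delta/4}\le H\le T$. For all $t\in[T,2T]$ outside a set of measure $O(T^{1-\delta/4})$,*
$$\int_t^{t+H}|\zeta(\tfrac12+iu)|^4du=(t+H)\mathcal P(\log(t+H))-t\mathcal P(\log t)+O(HT^{-\delta/8}).$$

Put $\mathcal Z(t)=|\zeta(\frac12+it)|^4$, $\hat f(u)=\int f(t)e^{itu}dt$ and $\phi_G(t)=G^{-1}\phi(t/G)$. Theorem 1 will be deduced from

**THEOREM 2.** *Let $\phi$ be a real even Schwartz function with $\hat\phi$ supported in $1\le|u|\le4$. There is an absolute constant $\eta>0$ such that*
$$\int_{T/2}^{4T}(\mathcal Z*\phi_G)^2(t)\,dt\ll T^{1-\eta/3}\qquad(T^{1/2-\eta}\le G\le T^{1/2+\eta}).\tag{2.2}$$

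We use parameters $Z$, $\ell=Z^A$ and $S\ge\ell$, each a fixed and sufficiently small positive power of $T$. Here $A$ is a large absolute constant. We always assume
$$T^{1/2}/Z\le G\le T^{1/2}Z,\qquad K=T/G.$$
The letters $c,C$ denote positive constants which may change from line to line. The exponents in $Z^C$ and $\ell^C$ do not depend on $A$, and $X\lesssim Y$ means $X\ll Z^CY$. Quantities that are $O_j(T^{-j})$ for every $j$ are *negligible* and are omitted.

A *weight* is a smooth function whose derivatives of order $j$ are $\ll_jZ^{Cj}$. We fix a smooth $\psi\ge0$ of integral 1 supported in $(1,2)$, and a smooth $\chi_0$ supported in $(-1,1)$ whose integer translates sum to 1. For functions of $t$ we put
$$\|f\|_p=\Big(\frac1T\int|f|^p\Big)^{1/p},\qquad \mathcal L(f)=\frac1T\int f\mathcal Z,\qquad F(\tau)=f(Te^\tau).$$
We call $f$ *admissible* if it is smooth, supported in $[T/6,6T]$ and $O(S)$, and if $\hat f(u)\ll_j(T+|u|)^{-j}$ unless $|u|\asymp1/G$. Then $F'\ll SK$.

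## 3. An $L^4$ estimate for Farey measures

A *Farey measure of order $B$* is a 1-periodic measure
$$\lambda=B^{-1}\sum_{(m,n)=1}\omega(n/B)\,\delta_{m/n},$$
where $\omega$ is a weight supported in a fixed compact subset of $(0,\infty)$. For $T^{1/3}\le N\le T$ put
$$\varphi_{x,\xi}(y)=N^{1/4}\psi(N^{1/2}(y-x))e^{i\xi y},\qquad V\lambda(x,\xi)=\langle\lambda,\varphi_{x,\xi}\rangle .$$
On $L^2(\mathbb R)$ the map $V$ is a constant multiple of an isometry.

**Lemma 1.** *If $N^{1/2}\le B^2\lesssim N$, then $\int_0^1\int_{\xi\asymp N}|V\lambda|^4d\xi\,dx\lesssim N$.*

**Proof.** Put $k=N^{1/2}$ and $U=Bk^{-1/2}$, so that $1\le U^2\lesssim k$. Let $L^*$ be the set of primitive vectors of a unimodular lattice $L\subset\mathbb R^2$. For a weight $W$ supported in a fixed compact subset of $u_2>0$, let
$$\Theta(L,\nu;W)=U^{-1}\sum_{u\in L^*}W(u/U)e^{-i\nu u_1/u_2}.$$
Then $|V\lambda(x,\xi)|=|\Theta(L_x,\xi/k;W)|$, where $L_x=\{(k^{1/2}(m-nx),k^{-1/2}n)\}$ and $W(u)=\omega(u_2)\psi(u_1/u_2)$.

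We first show, with $dL$ the invariant probability measure, that
$$\int\int_{\nu\asymp k}|\Theta(L,\nu;W)|^4d\nu\,dL\lesssim k.\tag{3.1}$$
By invariance it suffices to fix $L$ and average smoothly over its images under $u\mapsto(u_1,u_2+\theta u_1)$, $|\theta|\le c$. The slope $z=u_1/(u_2+\theta u_1)$ satisfies $dz/d\theta=-z^2$. Expanding the fourth power gives the phase $-\nu\Phi_1$, where $\Phi_j=z_1^j+z_2^j-z_3^j-z_4^j$.

We have $\Phi_j'=-j\Phi_{j+1}$ and $\Phi_j\ll_j|\Phi_1|+|\Phi_2|$. So $|\Phi_1|+|\Phi_2|$ has constant order in $\theta$. Integration by parts in $\nu$ or $\theta$ leaves only the quadruples with $|\Phi_1|+|\Phi_2|\lesssim1/k$ at $\theta=0$. For these, $(z_1-z_3)(z_1-z_4)\lesssim1/k$, and $z_2$ is determined to within $Z^C/k$. The slopes are bounded and $\gg U^{-2}$ apart, so there are $\lesssim U^4$ such quadruples. This proves (3.1), by the classical Córdoba–Fefferman argument.

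Now let $gu=(\alpha u_1,\theta u_1+u_2/\alpha)$, with $1\le\alpha\le2$ and $|\theta|\le c/k$. This sends the slope $z$ to $\alpha^2z/(1+\alpha\theta z)$. Hence $\Theta(L,\nu;W)=\Theta(gL,\nu/\alpha^2;W_{g,\nu})$, where the $W_{g,\nu}$ are weights, uniformly in $g$ and $\nu$. Expanding them in Fourier series gives
$$|\Theta(L,\nu;W)|^4\lesssim\sum_j|\Theta(gL,\nu/\alpha^2;W_j)|^4,$$
with $\lesssim1$ weights $W_j$ independent of $g,\nu$.

We take $L=L_x$ and average over $x$ and $g$. The lattice $gL_x$ has the primitive vector $v=k^{1/2}(\alpha,\theta)$. In the coordinates $(v,x)$, the invariant measure on pairs (lattice, primitive vector) is a constant times $dv\,dx$. The vector $v$ runs over a rectangle of area $\asymp1$, contained in a triangle of bounded area with a vertex at $0$. Any lattice has $O(1)$ primitive vectors in such a triangle. So the average is dominated by $dL$, and (3.1) gives the lemma. ∎

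Let $\mathcal A$ be an operator with smooth compactly supported kernel, and put $[\mathcal A]_p=(N^{-1}\operatorname{tr}|\mathcal A|^p)^{1/p}$. We call $\mathcal A$ *$(\Delta,\Xi)$-local* if $\langle\mathcal A\varphi_{x',\xi'},\varphi_{x,\xi}\rangle$ is negligible, with rapid decay at infinity, unless
$$x\ll1,\qquad \xi\asymp N,\qquad x-x'\lesssim\Delta,\qquad \xi-\xi'\lesssim\Xi.$$

**Lemma 2.** *Let $N^{-1/2}\le\Delta\lesssim1$ and $N^{1/2}\le\Xi\le N^{3/4}$. Let $\lambda,\lambda'$ have orders with $\Delta^{-1}\lesssim B^2,B'^2\lesssim N$. If $\mathcal A$ is $(\Delta,\Xi)$-local, then*
$$N^{-1}\langle\mathcal A\lambda',\lambda\rangle\lesssim(\Delta\Xi)^{1/p}[\mathcal A]_p\qquad(p=2,4).$$

**Proof.** Cover the relevant region by $\lesssim N/(\Delta\Xi)$ boxes $\mathcal B$ of size $\Delta\times\Xi$, and put $\mu(\mathcal B)=\int_{\mathcal B}|V\lambda|^2$. Then
$$\sum\mu(\mathcal B)^2\lesssim N\Delta\Xi.$$
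For $B^2\ge N^{1/2}$ this follows from Lemma 1. Otherwise each window contains $O(1)$ fractions, and $\mu(\mathcal B)\ll\Xi B^{-2}(1+B^2\Delta)\lesssim\Delta\Xi$. The same holds for $\lambda'$.

Split $V\mathcal AV^*$ into the blocks $1_{\mathcal B}V\mathcal AV^*1_{\mathcal B'}$. Only $\lesssim1$ offsets between $\mathcal B$ and $\mathcal B'$ matter. For a fixed offset the blocks have mutually orthogonal domains and ranges, so the $p$-th powers of their norms sum to $O(\operatorname{tr}|\mathcal A|^p)$. Hölder's inequality finishes the proof. ∎

## 4. Reduction to traces

A *system* consists of the following data:

- numbers $1\le Y,R\lesssim1$, with $N=TR^2/(Y\ell)$;
- a set $\mathcal G$ of $O(\ell)$ matrices $\gamma=\begin{pmatrix}a&b\\q&d\end{pmatrix}\in SL_2(\mathbb Z)$ with $q\asymp\ell^{1/2}$, $a\asymp Yq$, $d\ll q$, whose ratios $d/q$ are spaced by a large multiple of $1/\ell$;
- weights $w_\gamma,w'_\gamma$ supported well inside $I_\gamma=\{|y|\le2:\ y+d/q\asymp1/R\}$;
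- a complex $s$ with $s\ll\log T$, $\operatorname{Re}s\ll1/\log T$, for which we write $f_s(t)=(t/T)^sf(t)$.

Put
$$P_\gamma(y)=(ay+b)(qy+d),\qquad p_\gamma=P'_\gamma/P_\gamma,\qquad \tau_\gamma=\sigma+\log(NP_\gamma(y)/T).$$
Here $\sigma$ is a bounded real variable, and we abbreviate the index $\gamma_i$ to $i$. The polynomials $P_\gamma$ have discriminant 1 and coefficients $\lesssim\ell$. The closed intervals between their two roots are pairwise disjoint. On $I_\gamma$ we have $P_\gamma\asymp T/N$, $p_\gamma\asymp R$ and $(\log\gamma y)'=1/P_\gamma$. For $\gamma_1\ne\gamma_2$, on $I_1\cap I_2$,
$$|p_1-p_2|\gg J_{12}:=|d_1/q_1-d_2/q_2|\gg1/\ell.\tag{4.1}$$

Let $\mathcal A_\gamma(f)$ be the operator with kernel
$$\frac{w_\gamma(y)w'_\gamma(y')}{2\pi\sqrt{P_\gamma(y)P_\gamma(y')}}\,\widehat{f_s}\Big(\log\frac{\gamma y}{\gamma y'}\Big).$$
In the variable $\log\gamma y$, this is the Fourier multiplier $f_s$ between two cutoffs supported on intervals of length $\ll N/T$. The Kato–Seiler–Simon inequality $\operatorname{tr}|w(x)f(D)|^4\ll\int|w|^4\int|f|^4$ [S, Theorem 4.1] therefore gives
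$$[\mathcal A_\gamma(f)]_4\lesssim\|f\|_4.\tag{4.2}$$
We put $\mathcal T=N^{-1}\operatorname{tr}(\mathcal A_1\mathcal A_2^*\mathcal A_3\mathcal A_4^*)$, and let $\sum^*$ run over quadruples of distinct elements of $\mathcal G$.

**Lemma 3.** *For each admissible $f$ there is a system such that*
$$\mathcal L(f)\ll Z^{-1/3}(1+\|f\|_2)+Z^C\Big(\ell^{-1}\|f\|_4^4+\ell^{-3}\sum\nolimits^*|\mathcal T|\Big)^{1/4}.$$

**Proof.** By [BCR, Lemma 1], for $t\asymp T$,
$$|\zeta(\tfrac12+it)|^2=\frac1{\pi i}\sum_{m,n\ge1}\frac{(m/n)^{it}}{\sqrt{mn}}\int_{(2)}\Big(\frac t{2\pi mn}\Big)^s(1-4s^2)e^{s^2}\frac{ds}s+O(T^{-2/3}).$$
Restricting to $(m,n)=1$ inserts a factor $\zeta(1+2s)$. We use this formula twice, decompose dyadically in $x=m/n$ and in $n$, and discard $mn>T^{1+\varepsilon}$. We then move the contours to $\operatorname{Re}s=1/\log T$ and truncate them at height $\log T$.

The kernel $\widehat{f_s}(\log(x/x'))$ forces $x\asymp x'$ and is invariant under $(x,x')\mapsto(1/x',1/x)$. So, at the cost of $T^\varepsilon$, it suffices to bound
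$$\mathcal L_0=\frac1{TY}\iint k(x,x')\,d\bar\lambda(x)\,d\lambda'(x'),\qquad k=w\Big(\frac xY\Big)w'\Big(\frac{x'}Y\Big)\widehat{f_s}\Big(\log\frac x{x'}\Big).$$
Here $Y\ge1$, the weights $w,w'$ restrict to $x\asymp x'\asymp Y$, and the orders satisfy $YB^2,YB'^2\ll T^{1+\varepsilon}$.

*(i) Small orders.* Suppose that $B\le B'$ and $B^2\le G/(YZ)$. Write $\mathcal L_0=T^{-1}\int f_s\bar DD'$ with Dirichlet polynomials $D,D'$. In $D'$ we keep only the $x'$ with $|x-x'|\asymp Y/G$ for some $x$. If there are any, then $BB'\gg G/Y$, and their number is $\ll YB^2\cdot B'^2Y/G$. The mean value theorem shows that $D'$ has mean square $\ll T^\varepsilon/Z$. The frequencies of $D$ are $\gg Z/G$ apart, so $\|fD\|_2\ll\|f\|_2$. Hence $\mathcal L_0\ll T^\varepsilon Z^{-1/2}\|f\|_2$. From now on $B^2,B'^2>G/(YZ)$.

*(ii) Large $Y$.* Put $N=T/Y$, $\bar x=(x+x')/2$ and $h=x-x'$. By periodicity $\mathcal L_0=N^{-1}\langle\mathcal A\lambda',\lambda\rangle$, where $\mathcal A$ has kernel
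$$Y^{-2}\chi_0(\bar x)\sum_jk(x+j,x'+j).$$
This is negligible unless $|h|\asymp Y/G$. The phase $t\log\frac{x+j}{x'+j}$ then has $j$-derivative of size $K/Y$. If $Y>KZ$, Poisson summation in $j$ shows that the kernel is negligible.

Otherwise $\mathcal A$ is $(YT^{-1/2},N^{1/2})$-local. Indeed, each application of $\partial_x+\partial_{x'}$ costs $\lesssim N^{1/2}$, and integration by parts in $x$ for fixed $t$ forces $\xi\asymp N$.

By Taylor's formula,
$$k(x,x')=(ww')(\bar x/Y)\widehat{f_s}(h/\bar x)+O(Z^CT^{1/2}\|f\|_2).$$
The error contributes $\lesssim G^{-1/2}\|f\|_2\lesssim Y^{-1/2}\|f\|_2$ to $[\mathcal A]_2$. We take the Fourier transform of the main term in $h$ and remove $ww'$ by Mellin inversion. This leaves functions $Y^{-1}\chi_0(\bar x)\sum_jf_1(\xi(\bar x+j))$ on $\xi\asymp N$, with $f_1$ admissible and $|f_1|\asymp|f|$. By the formulas of Poisson and Parseval,
$$\int_{\xi\asymp N}\int_0^1\Big|\sum_jf_1(\xi(x+j))\Big|^2dx\,d\xi=\sum_{|n|\asymp N/G}\int_{\xi\asymp N}\Big|\hat f_1\Big(\frac{2\pi n}\xi\Big)\Big|^2\frac{d\xi}{\xi^2}\ll T\|f\|_2^2.$$
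Thus $[\mathcal A]_2\lesssim Y^{-1/2}\|f\|_2$, and Lemma 2 gives $\mathcal L_0\lesssim Y^{-1/4}\|f\|_2$. This suffices unless $Y\lesssim1$.

*(iii) The case $Y\lesssim1$.* With $Q=\ell^{1/2}$, put
$$\Omega(x)=\sum_{(a,q)=1}\psi(q/Q)\,\psi\big(Q^2(a/q-x)/R\big).$$
Its mean is $\Omega_0\asymp R$. By the bound for Ramanujan sums, its $n$-th Fourier coefficient is $\ll RQ^{-1}d(|n|)(1+R|n|/Q^2)^{-2}$ for $n\ne0$. So $1-\Omega/\Omega_0$ has mean square $\ll T^\varepsilon/R$.

Insert the factor $1-\Omega(x)/\Omega_0$ into $\mathcal L_0$, and argue as in (ii) with the sum over $j$ estimated trivially. The result is $\lesssim R^{-1/2}\|f\|_2$. We choose $R=Z^C$ large enough to make this $\ll Z^{-1}\|f\|_2$.

In the part with $\Omega/\Omega_0$, complete $(a,q)$ to $\gamma$ and put $x=\gamma y$, $x'=\gamma y'$. We sum over all completions with the factor $\chi_0(y)$. Since $a/q-x=1/(q(qy+d))$, both $y$ and $y'$ may be restricted to $I_\gamma$.

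The matrix $\gamma$ permutes primitive vectors, and sends $y=m/n$ to a fraction with denominator $n(qy+d)$. Hence $n\asymp BR/Q$, and Mellin inversion of $\omega(n(qy+d)/B)$ separates $n$ from $y$ and $\gamma$. The same applies to $y'$. Each ratio $d/q$ occurs $\ll Y$ times, so the matrices split into $\lesssim1$ sets with the required spacing.

Therefore, for some system, this part is
$$\lesssim N^{-1}|\langle\mathcal A\lambda_1',\lambda_1\rangle|,\qquad \mathcal A=\ell^{-1}\sum_{\gamma\in\mathcal G}\mathcal A_\gamma(f),$$
with Farey measures of orders $BR/Q$ and $B'R/Q$. Now $y-y'\lesssim\ell/G$, and $\partial_y+\partial_{y'}$ costs $\lesssim K$. So $\mathcal A$ is $(\sqrt{\ell/N},\sqrt{\ell N})$-local, and Lemma 2 gives the bound $\lesssim\ell^{1/4}X$, where $X=[\mathcal A]_4$.

Expand $X^4$ and remove repeated indices by inclusion–exclusion. With $\alpha=\max[\mathcal A_\gamma]_4$, Hölder's inequality gives
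$$X^4\ll\ell^{-4}\sum\nolimits^*|\mathcal T|+\ell^{-1}\alpha^2X^2+\ell^{-2}\alpha^3X+\ell^{-2}\alpha^4.$$
Thus $X^4\ll\ell^{-4}\sum^*|\mathcal T|+\ell^{-2}\alpha^4$, and (4.2) completes the proof. ∎

**Lemma 4.** *Let $\gamma_1,\dots,\gamma_4$ be distinct, and let $\mathcal A_i=\mathcal A_{\gamma_i}(f_i)$ with $f_i$ admissible. If all $f_i=f$, then*
$$\mathcal T\lesssim\|f\|_2^4(J_{12}J_{34})^{-1/2}.\tag{4.3}$$
*In general, with $F_i^\pm=F_i$ for odd $i$ and $F_i^\pm=\bar F_i$ for even $i$,*
$$\mathcal T=\int\mathcal K(\mathbf v)\iint\mathcal W(y,\sigma)\prod_{i=1}^4F_i^\pm(\tau_i+h_i)\,dy\,d\sigma\,d\mathbf v+O(T^{-1/10}).\tag{4.4}$$
*Here $\mathbf v=(v_i,v_i')\in\mathbb R^8$, $|\mathbf v|\le\ell^2$, and $h_i=(v_ie^{-\sigma}+v_i'p_i(y))/K$. Moreover $\int|\mathcal K|\ll\ell^C$ and $\hat{\mathcal K}\ll1$, and $\mathcal W$ is a bounded weight supported in $y\in\bigcap I_i$, $\sigma\ll1$.*

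**Proof.** We have $\operatorname{tr}|\mathcal A_1\mathcal A_2^*|^2\ll\iint|f(t_1)f(t_2)I(t_1,t_2)|^2dt_1dt_2$, where
$$I=\int\frac{w_1'\overline{w_2'}}{\sqrt{P_1P_2}}\,e^{-i(t_1\log\gamma_1y-t_2\log\gamma_2y)}dy.$$
The derivative of the phase is the rational function $-P_2^{-1}(t_1P_2/P_1-t_2)$. By (4.1) it exceeds $(NJ_{12})^{1/2}$ in modulus outside an interval of length $\ll(NJ_{12})^{-1/2}$. The first derivative test gives $I\lesssim(N/T)(NJ_{12})^{-1/2}$. So $[\mathcal A_1\mathcal A_2^*]_2^2\lesssim\|f\|_2^4/J_{12}$, and (4.3) follows by Cauchy's inequality.

For (4.4), expand the kernel of $\mathcal A_i$ about $(y+y')/2$. Up to $O(\ell^2ST^{1/2})$ on $y-y'\lesssim\ell/G$, it is the kernel of the Weyl operator with symbol
$$a_i(y,\xi)=w_i(y)w_i'(y)\,(f_i)_s(\xi P_i(y)).$$
The error operator has norm $\ll\ell^4S$ and $[\cdot]_2\ll\ell^4ST^{-1/4}$. Hence it has $[\cdot]_4\ll\ell^4ST^{-1/8}$, which is acceptable.

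In the variables $(Ky,K\xi/N)$, the Fourier transforms of the $a_i$ are negligible outside a disc of radius $Z^C$. By the composition formula for Weyl operators [F, Chapter 2], the trace is a constant times
$$\int_{\zeta_1+\dots+\zeta_4=0}e^{i\mathfrak q(\zeta)}\prod\widehat{a_i^\pm}(\zeta_i),$$
where $\mathfrak q$ is a real quadratic form with coefficients $\ll K^2/N\lesssim\ell$. Multiply $e^{i\mathfrak q}$ by a smooth cutoff and write the product as $\hat{\mathcal K}$. Then $\mathcal K$ is negligible for $|\mathbf v|>\ell^2$, and the trace becomes
$$\frac1{2\pi}\int\mathcal K(\mathbf v)\iint\prod a_i^\pm(y+v_i'/K,\ \xi+v_iN/K)\,dy\,d\xi\,d\mathbf v.$$
Put $\xi=Ne^\sigma$ and linearize in $\mathbf v$. The error in $\mathcal T$ is $O(\ell^CS^4/K)$, and (4.4) follows. ∎

## 5. Smoothing estimates

A rational function has *small height* if it is a quotient of integer polynomials of bounded degree with coefficients $\ll\ell^C$. If such an $r$ is non-zero, then
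$$|r(y)|\ge\rho\,\ell^{-C}\quad\text{on }[-2,2],\text{ outside }O(1)\text{ intervals of total length }\ll\rho^c.\tag{5.1}$$

**Lemma 5.** *Let $\gamma_1\ne\gamma_2$. Let $r\ne0$ have small height, and suppose it is not a constant multiple of an integer power of $P_2/P_1$. Let $k_1,k_2$ be real measurable functions with $|k_1|\asymp1$. Then the set of $(y,\sigma)$ with $y\in I_1\cap I_2$ and $|k_2(\tau_2)-r(y)k_1(\tau_1)|\le\rho$ has measure $\ll\ell^C\rho^c$.*

**Proof.** We may assume that $\rho$ is smaller than a large negative power of $\ell$. Regard $\mathcal R=\log|r|$ as a function of $\tau_2-\tau_1=\log(P_2/P_1)$. Then $\mathcal R''$ is a rational function of $y$ of small height. If it vanished identically, we would have $r'/r=m(p_2-p_1)$, with $m\in\mathbb Z$ by comparison of residues. This is excluded.

By (5.1) we may therefore restrict $y$ to an interval on which $r$ is finite and $|r|,|\mathcal R''|\ge\rho^{1/4}\ell^{-C}$. Let $\mathcal S$ be the corresponding part of our set, in the coordinates $(\tau_1,\tau_2)$. By (4.1) this change of coordinates costs at most $\ell^C$. On $\mathcal S$,
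$$\log|k_2(\tau_2)|-\log|k_1(\tau_1)|=\mathcal R(\tau_2-\tau_1)+O(\ell^C\rho^{3/4}).$$
Suppose that an axis-parallel rectangle has its corners in $\mathcal S$. The alternating sum over the corners shows that its area is $\ll\ell^C\rho^{1/2}$. Such rectangles form a set of measure $\ll\ell^C\rho^{1/4}$. By Cauchy's inequality this measure is also $\gg|\mathcal S|^4$. ∎

Fix $\varpi=\varpi_1^2$, with $\varpi_1$ real, smooth and compactly supported, and $\int\varpi=1$. Put $\varpi_M(\tau)=M\varpi(M\tau)$.

**Lemma 6.** *Let $\gamma_1,\dots,\gamma_4$ be distinct, with $P_1,P_2,P_3$ linearly independent. Let $\mathcal Q$ be a bounded square in the coordinates $(y,\tau_4)$, with $y\in\bigcap I_i$. For Lipschitz functions $|g_i|\le1$ and $M\ge1$,*
$$\iint_{\mathcal Q}(g_1-g_1*\varpi_M)(\tau_1)\,g_2(\tau_2)\,g_3(\tau_3)\,dy\,d\sigma\ll\ell^CM^{-c}.$$

**Proof.** The Littlewood–Paley piece of $g_1-g_1*\varpi_M$ at frequency $\Lambda$ is $\ll\min(1,\Lambda/M)$. So it suffices to bound the integral of $g_1g_2g_3$ by $\ell^C\Lambda^{-c}$, when $g_1$ is bounded and has spectrum in $|\nu|\asymp\Lambda$. We may assume that $\Lambda$ exceeds a large power of $\ell$.

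Put $\beta=\Lambda^{-2/3}$ and use $(\tau_2,\tau_3)$ as coordinates. Within $O(\beta)$ of a point where $\tau_i=x_i$,
$$\tau_1=x_1+\alpha(\tau_2-x_2)+(1-\alpha)(\tau_3-x_3)+O(\ell^C\beta^2),\qquad\alpha=\frac{p_1-p_3}{p_2-p_3}.$$
Let $g_{i,x}(v)=g_i(x+\beta v)\psi(v)$ for $i=2,3$. Define $g_{1,x}$ in the same way, with a smooth window equal to 1 on $|v|\le\ell^3$. Apart from $O(\ell^C\Lambda^{-1/3})$, our integral is at most $\ell^C$ times the integral over $\mathcal Q$ of
$$\Big|\iint g_{1,x_1}(\alpha v_2+(1-\alpha)v_3)\,g_{2,x_2}(v_2)\,g_{3,x_3}(v_3)\,dv_2\,dv_3\Big|.$$
By Fourier inversion and Cauchy's inequality, the square of this expression is
$$\ll\ell^C\int|\hat g_{1,x_1}(\nu)\,\hat g_{2,x_2}(-\alpha\nu)|^2d\nu\le\ell^C\sum_{|n_2+\alpha n_1|\le\ell^3}\mu_1(x_1,n_1)\mu_2(x_2,n_2),$$
where $\mu_i(x,n)=\sup_{[n,n+1]}|\hat g_{i,x}|^2$. We have $\sum_n\mu_i(x,n)\ll\ell^C$, and the terms with $|n_1|\not\asymp\beta\Lambda$ contribute $O(1/\Lambda)$.

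The integral over $\mathcal Q$ is linear in each $\mu_i$. At the cost of $\ell^C$, we may thus take $\mu_i(x,\cdot)$ to be a unit mass at a point $n_i(x)$. Now apply Lemma 5 with $k_i=n_i/(\beta\Lambda)$, $r=-\alpha$ and $\rho=\ell^3\Lambda^{-1/3}$.

It remains to check its hypothesis. With $D_{ij}=P_i'P_j-P_iP_j'$, we have $\alpha=P_2D_{13}/(P_1D_{23})$. Suppose that $D_{13}/D_{23}$ is a constant multiple of $(P_2/P_1)^m$.

- If $m<0$, then $D_{13}$ vanishes at the roots of $P_1$. But it equals $P_1'P_3\ne0$ there.
- If $m>0$, then $D_{23}$ vanishes at both roots of $P_1$. By Rolle's theorem for $P_2/P_3$ it also vanishes between the roots of $P_2$. This is impossible, as $D_{23}\ne0$ has degree at most 2.
- If $m=0$, then $P_1,P_2,P_3$ are linearly dependent. ∎

Put
$$\mathcal MF(\tau)=\sup_{\kappa\in\mathbb R}\Big|\frac KS\int F(\tau+h)\psi(Kh/S)e^{-iK\kappa h}dh\Big|.$$

**Lemma 7.** *In Lemma 4, suppose that the $P_i$ span a space of dimension 3 and that $\|f_i\|_3\lesssim1$ for all $i$. If $\int\mathcal MF_i\ll S^{-c_1}$ for some $i$, then $\mathcal T\ll\ell^CS^{-c}$, with $c>0$ depending only on $c_1$.*

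**Proof.** Fix $\mathbf v$ in (4.4). After relabelling, we may assume that $i=1$ and that $P_1,P_2,P_3$ are independent. Conjugations are immaterial.

Let $S_1\le S^{1/10}$. For $i\ge2$ replace $F_i$ by $F_i\min(1,S_1/|F_i|)$. This preserves the Lipschitz bound and changes $F_i$ by $\lesssim S_1^{-1/2}$ in $L^2$. Any two of the $\tau_i+h_i$ are coordinates with Jacobian $\gg1/\ell$. So Cauchy's inequality shows that the integral changes by $O(\ell^CS_1^{-1/2})$.

Cut the region into squares $\mathcal Q$ of side $S^{-20}$ in the coordinates $(y,\tau_4)$. On each square we freeze $\mathcal W$, the $h_i$, and $c_i=p_i-p_4$, with acceptable errors. Let $I(\mathcal Q)$ be the mean of $\prod F_i(\tau_i+h_i)$ over $\mathcal Q$. Van der Corput's inequality in $y$, for fixed $\tau_4$ and with shifts $|u|\le cS/(K\ell)$, gives
$$|I(\mathcal Q)|^2\ll S_1^2\,\mathbb E_u\Big|\frac1{|\mathcal Q|}\iint_{\mathcal Q}\prod_{i\le3}g_i(\tau_i)\Big|+S^{-1},$$
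where $\mathbb E$ denotes an average and
$$g_i(\tau)=F_i(\tau+h_i+uc_i)\overline{F_i(\tau+h_i)}.$$

Take $M=S^C$ with $C$ large. By Lemma 6 we may replace $g_1$ by $g_1*\varpi_M$. Up to $O(S^{-1})$, the latter equals $\mathcal C_\tau(uc_1)$, where
$$\mathcal C_\tau(h)=\int F^\tau(v+h)\overline{F^\tau(v)}\,dv,\qquad F^\tau(v)=F_1(v)M^{1/2}\varpi_1(M(\tau-v)).$$
Since $1/\ell\ll|c_1|\ll\ell$, we obtain
$$\sum_{\mathcal Q}|\mathcal Q||I(\mathcal Q)|^2\ll\ell^CS_1^6\Big(\int\mathbb E_{|h|\le cS/K}|\mathcal C_\tau(h)|\,d\tau+S^{-1}\Big).\tag{5.2}$$

Majorize the average over $h$ by the autocorrelation of $\tilde\psi(h)=(K/S)\psi(Kh/S)$. Plancherel's theorem gives
$$\mathbb E_h|\mathcal C_\tau(h)|^2\ll\iint|\widehat{F^\tau}(\nu)|^2|\widehat{F^\tau}(\nu')|^2|\hat{\tilde\psi}(\nu-\nu')|^2d\nu\,d\nu'.$$
For fixed $\nu$, the integral over $\nu'$ is $\ll(\mathcal MF_1)^2*\varpi_M(\tau)+S^{-2}$. Hence the integral in (5.2) is
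$$\ll\|F_1\|_{L^2}\big(\|\mathcal MF_1\|_{L^2}+S^{-1}\big).$$
Interpolation between $L^1$ and $L^3$ gives $\|\mathcal MF_1\|_{L^2}\lesssim S^{-c_1/4}$. Taking $S_1$ to be a small power of $S$ proves the lemma. ∎

## 6. Locally monochromatic weights

We call a function $f$ supported in $[T/6,6T]$ *monochromatic* if
$$F(\tau)=\sum_n\theta_n\,\psi(K\tau/S-n-\vartheta)\,e^{iK\kappa_n\tau},\qquad|\theta_n|\le1,\quad|\kappa_n|\asymp1,$$
for some real $\vartheta$ and real $\kappa_n$. Integration by parts shows that such a function is admissible.

**Lemma 8.** *There is $c_1>0$ such that $\mathcal L(f)\ll S^{-c_1}$ for every monochromatic $f$, provided that $S^{-c_1}\le GT^{-1/2}\le S^{c_1}$.*

**Proof.** Let $\mathcal U$ be the union of the intervals of length $S/K$ that carry the non-zero terms, and let $\kappa(\tau)=\kappa_n$ on the $n$-th interval. Put $\rho=S^{-1/4}$. We use Lemma 3 with $\ell$ a sufficiently small power of $S$.

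For $y\in I_\gamma$ and $\tau_\gamma\in\mathcal U$, put
$$\mathbf z_\gamma=\kappa(\tau_\gamma)\,(1,p_\gamma(y)).$$
A quadruple is *resonant* at $(y,\sigma)$ if its four vectors are defined and $|\mathbf z_1-\mathbf z_2+\mathbf z_3-\mathbf z_4|\le\rho$.

In (4.4) we have $F(\tau_i+h_i)=F(\tau_i)e^{iK\kappa(\tau_i)h_i}+O(\ell^C/S)$. The integral over $\mathbf v$ thus produces a bounded value of $\hat{\mathcal K}$. Cut the region into squares of side $S^{1/2}/K$. On all but a proportion $O(\ell S^{-1/2})$ of them, the $\kappa(\tau_i)$ are constant. On these the integrand is, up to $O(\ell^CS^{-1/2})$, a bounded multiple of a plane wave with frequency $K(\mathbf z_1-\mathbf z_2+\mathbf z_3-\mathbf z_4)$. Therefore
$$\mathcal T\ll\operatorname{meas}\{(y,\sigma):\text{the quadruple is resonant}\}+\ell^CS^{-1/4}.$$

Let $\mathfrak m$ be the sum of these measures over distinct quadruples, and let $c_2>0$ be a small absolute constant. If $A$ is large, Lemma 3 shows that
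$$\mathfrak m\le\ell^{3-c_2}\quad\Longrightarrow\quad\mathcal L(f)\ll Z^{-1/3}.\tag{6.1}$$
We prove two statements about the relation
$$\kappa(\tau)=\kappa_0e^{m\tau}+O(\rho^{1/2}),\qquad m\in\mathbb Z,\quad m\ll1.\tag{6.2}$$

*(a) If (6.2) holds throughout $\mathcal U$, then $\mathfrak m\le\ell^{3-c_2}$.*

Resonance forces $P_1^m-P_2^m+P_3^m-P_4^m$ to be $O(\ell^C\rho^{1/2})$. For $m=0$ we use $p_1-p_2+p_3-p_4$ instead. By (5.1), only quadruples for which this function vanishes identically matter. For $m\le0$ there are none, since the poles are distinct.

For $m\ge1$, fix $\gamma_1,\gamma_3$. We use Jarník's theorem [Ja]: a strictly convex curve in a square of side $X\ge1$ contains $O(X^{2/3})$ lattice points.

If $m\ge2$, the leading coefficients $(a_2q_2,a_4q_4)$ lie on such a curve. Each leading coefficient belongs to $\lesssim1$ matrices.

If $m=1$, both $P_2$ and $P_1+P_3-P_2$ have discriminant 1. So $P_2$ lies on a plane section of the quadric of discriminant 1. No three $P_\gamma$ are collinear, since polynomials on a line contained in this quadric have a common root. Jarník's theorem applies after projection to a coordinate plane.

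In both cases $\mathfrak m\lesssim\ell^{8/3}$.

*(b) If $\mathfrak m>\ell^{3-c_2}$, then a relation (6.2) holds on a union of intervals of $\mathcal U$ of measure $\ge\ell^{-C}$.*

By (4.1) the vectors $\mathbf z_\gamma$ are $\gg\ell^{-3}$ apart, so each point has $O(\ell^3)$ resonant quadruples. Hence a set of points of measure $\gg\ell^{-c_2}$ has $\gg\ell^{3-c_2}$ of them. At such a point, round the vectors to $\rho\mathbb Z^2$. The resulting set has $O(\ell)$ elements and additive energy $\gg\ell^{3-c_2}$.

The Balog–Szemerédi–Gowers theorem [TV, Theorem 2.29] gives a subset $\mathcal V$ with
$$|\mathcal V|\gg\ell^{1-Cc_2},\qquad|\mathcal V-\mathcal V|\ll\ell^{1+Cc_2}.$$
Any $\mathcal V'\subset\mathcal V$ meets one of its non-zero translates in at least $|\mathcal V'|(|\mathcal V'|-1)/|\mathcal V-\mathcal V|$ points. Five applications of this give a cube $(\gamma_\alpha)_{\alpha\in\{0,1\}^5}$, with $\gamma_{e_j}\ne\gamma_0$, such that
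$$\mathbf z_\alpha=\mathbf z_0+\sum_{j=1}^5\alpha_j(\mathbf z_{e_j}-\mathbf z_0)+O(\rho).\tag{6.3}$$
By the pigeonhole principle, one cube serves on a set $\mathcal S$ of measure $\gg\ell^{-33}$.

Drop the error term in (6.3), and regard it as a linear system over $\mathbb Q(y)$ for unknowns $k_\alpha$, with $\mathbf z_\alpha=k_\alpha(1,p_\alpha)$. We claim that, for some $j$, it implies a non-trivial linear relation between $k_0$ and $k_{e_j}$.

Let $k,k'$ be two solutions. The $2\times2$ matrices
$$X_\alpha=\binom{k_\alpha}{k'_\alpha}(1,p_\alpha)=X_0+\sum_j\alpha_jH_j$$
are all singular. Taking second differences, we see that $H_1,\dots,H_5$ are pairwise orthogonal for the quadratic form $\det$. Five orthogonal non-isotropic vectors cannot exist in dimension four. So for some $j$,
$$0=\det H_j=-(k_0k'_{e_j}-k_0'k_{e_j})(p_{e_j}-p_0).$$
If $k_0=0$ for every solution, the claim is clear. Otherwise fix $k$ with $k_0\ne0$. The solution space is then a union of five subspaces, so it equals one of them. This proves the claim.

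By Cramer's rule, the relation is a combination of the equations with coefficients of small height. Clearing denominators, we obtain integer polynomials $\Pi_0,\Pi_1$ of small height, not both zero, with
$$\Pi_0(y)\kappa(\tau_0)+\Pi_1(y)\kappa(\tau_{e_j})\ll\ell^C\rho\qquad\text{on }\mathcal S.$$
By (5.1) neither polynomial is zero. Moreover, with $r=-\Pi_0/\Pi_1$, we have $|\kappa(\tau_{e_j})-r(y)\kappa(\tau_0)|\le\rho^{1/2}$ on half of $\mathcal S$.

Lemma 5 now shows that $r$ is a constant multiple of $(P_{e_j}/P_0)^m=e^{m(\tau_{e_j}-\tau_0)}$. Here $m$ is bounded, because $r$ has bounded degree. Fixing a suitable $\tau_0$ gives (6.2) on a set of measure $\ge\ell^{-C}$. It extends to the intervals meeting that set, and (b) follows.

To finish, let $Z_2$ be a small power of $S$, and let $Z_1$ be a much smaller one. Apply (6.1) and (b) repeatedly with $Z=Z_1$, each time removing from $f$ the intervals supplied by (b). After at most $Z_1^{AC}$ steps the remainder contributes $O(Z_1^{-1/3})$. By (a) and (6.1) with $Z=Z_2$, each removed piece contributes $O(Z_2^{-1/3})$. Thus
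$$\mathcal L(f)\ll Z_1^{-1/3}+Z_1^{AC}Z_2^{-1/3}\ll Z_1^{-1/3}.\qquad∎$$

## 7. Proof of the theorems

**Proof of Theorem 2.** Let $Z=T^\eta$. Let $0\le w\le1$ be smooth at scale $T$, equal to 1 on $[T/2,4T]$ and supported in $[T/4,5T]$. Put $\mathcal E=w\cdot(\mathcal Z*\phi_G)$.

Suppose that $n$ disjoint intervals of length $T^{1/2}$ each carry $\mathcal Z$-mass at least $VT^{1/2}$, where $V\ge T^{3\varepsilon}$. Cover them by at most $2n$ intervals of length $VT^{1/2-2\varepsilon}$. Then (1.3) gives $n\ll T^{1/2+4\varepsilon}V^{-3}$. Consequently
$$\|\mathcal E\|_3\lesssim1.\tag{7.1}$$

Take $S$ to be a large power of $\ell$, and then $\eta$ sufficiently small. Let $\mathcal E_X=\mathcal E\min(1,X/|\mathcal E|)$, and put
$$f=(w\mathcal E_{\ell^{2/3}})*\phi_G,\qquad f^*=(w\mathcal E_S)*\phi_G,\qquad f^\circ=f^*-f.$$
After removal of negligible tails these functions are admissible. By (7.1) their $\|\cdot\|_3$ norms are $\lesssim1$, and
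$$\mathcal L(f)\ge\|\mathcal E\|_2^2-Z^C\ell^{-2/3},\quad\|f\|_2\ll\|\mathcal E\|_2,\quad\|f\|_4^4\lesssim\ell^{2/3},\quad\|f^\circ\|_2^2\lesssim\ell^{-2/3}.\tag{7.2}$$

We next bound $\int\mathcal MF^*$. Only $|\kappa|\asymp1$ matters in the definition of $\mathcal M$. Sampling $\tau$ on translates of $(S/K)\mathbb Z$ therefore gives
$$\int\mathcal MF^*\le\sup_\chi\Big|\int f^*(t)\chi(t)\frac{dt}t\Big|,$$
where $\chi$ runs over monochromatic functions. Since $\|\mathcal E-\mathcal E_S\|_1\lesssim S^{-2}$, the last integral equals $\mathcal L(\chi_1)+O(S^{-1})$, with
$$\chi_1=\big(w^2\cdot((T\chi/t)*\phi_G)\big)*\phi_G.$$
Convolution with $\phi_G$ multiplies $\chi$ by $\hat\phi(\kappa T/t)$, up to $O(1/S)$. So $\chi_1$ is a bounded multiple of a monochromatic function, up to $O(1/S)$. Lemma 8 and (1.1) give
$$\int\mathcal MF^*\ll S^{-c_1}.\tag{7.3}$$

Now apply Lemma 3 to $f$. Consider first the quadruples whose $P_i$ lie in a two-dimensional subspace. On the integer points of the span of $P_1,P_2$, the discriminant is an integral binary quadratic form. It is non-degenerate, because $P_1,P_2$ have no common root. By the theory of Pell's equation it represents 1 at only $O(\log\ell)$ points of size $\ll\ell^C$. There are thus $\lesssim\ell^2$ such quadruples, and for each of them $\mathcal T\lesssim\ell^{2/3}$ by (4.2) and (7.2).

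For the other quadruples, write $f=f^*-f^\circ$ in each of the four positions. Every term containing $f^*$ is $\ll\ell^CS^{-c}$, by Lemma 7 and (7.3). The remaining term is $\lesssim\ell^{-4/3}(J_{12}J_{34})^{-1/2}$, by (4.3) and (7.2). The spacing condition gives $\sum^*(J_{12}J_{34})^{-1/2}\ll\ell^4$. Altogether,
$$\|\mathcal E\|_2^2\ll Z^{-1/3}(1+\|\mathcal E\|_2)+Z^C\big(\ell^{-1/3}+\ell^CS^{-c}\big)^{1/4}.$$
For $A$ large this gives $\|\mathcal E\|_2^2\ll Z^{-1/3}$, which implies (2.2). ∎

**Proof of Theorem 1.** Let $\Phi$ be a real even Schwartz function, with $\hat\Phi=1$ on $[-1,1]$ and $\hat\Phi=0$ outside $[-2,2]$. Put $\phi=\Phi_{1/2}-\Phi$ and $G_1=T^{1/2}Z$. Let $G_0$ be the least number $2^{-j}G_1$ that is at least $T^{1/2}/Z$.

Let $\mathcal P_1(\log t)$ be the derivative of $t\mathcal P(\log t)$. By partial integration and (1.2), the function $\mathcal Z*\Phi_{G_1}-\mathcal P_1(\log t)$ has mean square $\ll T^\varepsilon Z^{-2}$ on $[T/2,4T]$. The difference $\Phi_{G_0}-\Phi_{G_1}$ is a sum of $O(\log T)$ functions $\phi_G$. So Theorem 2 gives
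$$\int_{T/2}^{4T}\big(\mathcal Z*\Phi_{G_0}(t)-\mathcal P_1(\log t)\big)^2dt\ll TZ^{-1/4}.\tag{7.4}$$

Choose a Schwartz function $\Psi\ge1_{[-1,1]}$ with $\hat\Psi$ supported in $[-1,1]$. Then $\mathcal Z*\Psi_{G_0}=(\mathcal Z*\Phi_{G_0})*\Psi_{G_0}$. By (7.4), the averages of $\mathcal Z$ over intervals of length $G_0$ therefore have mean square $\ll\log^8T$ on $[2T/3,7T/2]$.

The integral of $\mathcal Z-\mathcal Z*\Phi_{G_0}$ over $[t,t+H]$ is bounded by integrals of $\mathcal Z$ against rapidly decreasing functions of width $G_0$, centred at $t$ and at $t+H$. Its mean square on $[T,2T]$ is thus $\ll G_0^2\log^8T$. Together with (7.4) this yields
$$\int_T^{2T}\big(E_2(t+H)-E_2(t)\big)^2dt\ll TH^2Z^{-1/4}+T^2Z^{-2}\log^8T,$$
which gives (2.1) with $\delta=\eta/4$. ∎
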